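\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\T}{\mathbf T}
\newcommand{\Tb}{\overline{\mathbf T}}
\newcommand{\Rb}{\overline R}
\newcommand{\Ab}{\overline A}
\newcommand{\rb}{\overline r}
\newcommand{\rhob}{\overline\rho}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
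\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title{Cohen--Macaulay crystalline deformation rings\\ and the Wiles defect at $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
B\"ockle, Khare and Manning showed that the Wiles defect of a Hecke algebra is a sum of local defects when the local deformation rings are Cohen--Macaulay. The same hypothesis is what turns an isomorphism $R[1/p]=\T[1/p]$ into an integral one. At places above $p$, and in weights that are large compared with $p$, it has been accessible only over $\Q_p$.

Let $p\ge5$ and let $L/\Q_p$ be any unramified extension. We prove that the two-dimensional crystalline lifting rings of $G_L$, with the trace of Frobenius adjoined, are Cohen--Macaulay. The residual representation is arbitrary, and the weight ranges over a cone that contains every parallel weight $k\ge3$. For Hilbert modular forms of these weights with non-solvable residual image, we deduce an integral $R=\T$ theorem, a local-global formula for the Wiles defect, and a formula for the congruence number as the order of the adjoint Selmer group times local factors.
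\end{abstract}

\tableofcontents

\section{Introduction}

The theorems of Wiles and Taylor--Wiles identify a deformation ring $R$ with a Hecke algebra $\T$ and show that both are complete intersections. They therefore apply to torsion Galois representations, and they equate the congruence number of a newform with the order of a Selmer group. Kisin's form of the method \cite{Kis2} allows singular local conditions, but in general it gives only $R[1/p]=\T[1/p]$.

Much of the integral theory survives if the local deformation rings are Cohen--Macaulay. Then $R$ is torsion free \cite{KW,Sn2}. Moreover, B\"ockle, Khare and Manning \cite{BKM} proved that the error in Wiles's numerical formula, the \emph{Wiles defect}, is then a sum of invariants of the local rings. They work in weight two with a smooth condition at $p$, and they record the expectation that the Cohen--Macaulay property holds in much greater generality.

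At $p$ this property is known in a number of small weights, where the rings can be computed; see for instance \cite{Sn2}. In unbounded weight there are two results, both for $\Q_p$. Hu and Pa\v sk\=unas \cite{HP} treat crystabelline rings by the $p$-adic Langlands correspondence. Bao \cite{Bao} treats crystalline rings, and their enlargements by the trace of Frobenius, by patching the coherent cohomology of modular curves. We know of no such result for another $p$-adic field. Here we prove one for all unramified fields.

\subsection{A particular case of the main theorems}

We state the results in parallel weight. The general versions are Theorems \ref{thm:local} and \ref{thm:global}.

\begin{theorem}\label{thm:introlocal}
Let $p\ge5$, let $L/\Q_p$ be finite unramified, and let $\rb:G_L\to\GL_2(\F)$ be any continuous representation. For $k\ge3$ let $R^k$ be the fixed determinant crystalline lifting ring of $\rb$ with Hodge--Tate weights $\{0,k-1\}$ at every embedding. Let $a\in R^k[1/p]$ be the trace of the crystalline Frobenius. Then the finite $R^k$-algebra $\Rb{}^k=R^k[a]$ is Cohen--Macaulay.
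\end{theorem}

Adjoining $a$ corresponds to including the operators $T_v$, $v\mid p$, in the Hecke algebra. It is the counterpart at $p$ of the choice of a Frobenius eigenvalue in \cite{Cal2} and \cite[\S4]{BKM}.

\begin{theorem}\label{thm:introglobal}
Let $F$ be a totally real field in which $p\ge5$ is unramified. Let $f$ be a Hilbert newform of parallel weight $k\ge3$ and level prime to $p$ such that $\rhob_f$ has non-solvable image. At the set $\Sigma$ of places dividing the level, impose Cohen--Macaulay conditions as in \S\ref{sec:def} that are satisfied by $\rho_f$. Let $\Rb$ be the resulting crystalline deformation ring with the traces of Frobenius at $p$ adjoined, and let $\Tb$ be the corresponding Hecke algebra. Then $\Rb\cong\Tb$. At the augmentation $\lambda$ given by $f$ one has
\begin{align*}
\delta_\lambda(\Tb)&=\sum_{v\in\Sigma}\delta_\lambda(R_v)+\sum_{v\mid p}\delta_\lambda(\Rb{}^k_v),\\
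\ell\bigl(\Psi_\lambda(\Tb)\bigr)&=\ell\bigl(H^1_f(F,\ad^0\rho_f\otimes E/\cO)\bigr)+\sum_{v\in\Sigma\text{ or }v\mid p}c_v,
\end{align*}
where $c_v$ depends only on $\rho_f|_{G_{F_v}}$ and the local condition at $v$.
\end{theorem}

There is no upper bound on $k$, no ordinarity assumption, and no genericity assumption at $p$.

\subsection{Main ideas of the proof of Theorem \ref{thm:introlocal}}

Patching produces maximal Cohen--Macaulay modules. If one of them is cyclic and faithful, then the ring is Cohen--Macaulay. By the $q$-expansion principle, the dual of the lattice of integral cusp forms is cyclic over the full Hecke algebra. This use of $q$-expansions comes from Calegari \cite{Cal2} and Bao \cite{Bao}. Over a totally real field two difficulties arise.

First, the lattice has to be free over the diamond operators, and higher coherent cohomology obstructs this. Lan and Suh \cite{LS} prove the required vanishing in parallel weight when $p\ge[F:\Q]$. This does not suffice, because globalizing $\rb$ gives no control on $[F:\Q]$. The logarithmic cotangent bundle is, however, a sum of line bundles, and so the Deligne--Illusie method works in every dimension. Yang's positivity theorem \cite{Yang} then covers non-parallel weights too.

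Second, the patched module has to be supported on every component. Jiang \cite{J1,J2} has proved that regular de Rham eigensystems in the completed cohomology of Hilbert modular varieties are classical. So we need to show that every deformation has a non-zero eigenspace there. The usual route \cite{GN} is a Gelfand--Kirillov bound modulo $p$. Sorgdrager \cite{Sor} proved the corresponding bound in characteristic zero, and pointed out that it does not directly give the bound modulo $p$. We avoid the latter. We carry out a version of his computation with Casimir operators over an affinoid in the deformation space. As in work of Zhao and Hu \cite{ZH}, the module becomes finite over the Iwasawa algebra of a ramified torus. Its support can then be found by commutative algebra.

\subsection{Broader context}

Iyengar, Khare and Manning \cite{IKM} factor congruence ideals into local and global terms when the condition at $p$ is smooth. They also announce work with Diamond, over $\Q$, that relates local terms at $p$ to Tamagawa numbers. Theorem \ref{thm:introglobal} provides such a factorization for Hilbert modular forms of unbounded weight.

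We do not evaluate the terms at $p$, so we do not prove the Bloch--Kato formula for $L(1,\ad^0f)$. We make no claim about ramified $L$, about weights outside the cone of Definition \ref{def:ample}, or about the ring $R^k$ without $a$. The main theorems depend on Jiang's classicality theorem, which is at present a preprint.

\subsection{Structure of the paper}

The algebra of Iwasawa modules is in \S\ref{sec:alg}, and the deformation rings are introduced in \S\ref{sec:def}. In \S\ref{sec:mod} we show that their points of characteristic zero are modular. Section \ref{sec:coh} concerns integral cusp forms. The local theorem is proved in \S\ref{sec:cm} and the global one in \S\ref{sec:defect}.

\subsection{Notation}

Throughout, $p\ge5$. The coefficient field $E/\Q_p$ has ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge it freely, which does not affect our assertions. We write $\ell$ for length over $\cO$, and $\varepsilon$ for the cyclotomic character, which has Hodge--Tate weight $1$. The field $F$ is totally real of degree $d$ and unramified at $p$, and $\Sigma_p$ is its set of places above $p$.

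For an augmentation $\lambda:A\to\cO$ put $\Phi_\lambda(A)=\ker\lambda/(\ker\lambda)^2$. If $A$ is finite flat over $\cO$ and $\Phi_\lambda(A)$ is finite, put
\[
\Psi_\lambda(A)=\cO/\lambda(A[\ker\lambda]),\qquad \delta_\lambda(A)=\ell(\Phi_\lambda(A))-\ell(\Psi_\lambda(A)).
\]
In \cite[\S3]{BKM} the defect $\delta_\lambda$ is extended to flat Cohen--Macaulay algebras whose generic fibre is regular at $\lambda$. We omit the normalizing factor $\ell(\cO/p)$ used there. For a semilocal ring these invariants refer to the local factor through which $\lambda$ passes.

\section{Iwasawa modules with an infinitesimal character}\label{sec:alg}

Put $\cO_p=\cO_F\otimes\Z_p$, and let $\mathsf e,\mathsf f,\mathsf h$ be the standard basis of $\mathfrak{sl}_2$. Define subgroups of $\mathrm{SL}_2(\cO_p)$ by
\[
K=\exp\bigl(p^5(\cO_p\mathsf e+\cO_p\,p\mathsf f+\cO_p\mathsf h)\bigr),\qquad
\Gamma=\exp\bigl(p^5\cO_p(\mathsf e+p\mathsf f)\bigr).
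\]
Then $K$ is uniform of dimension $3d$, and $\Gamma\cong\Z_p^d$. Each embedding $\tau:F\to E$ gives a factor $\mathfrak{sl}_2$ of $\mathrm{Lie}(K)\otimes E$, with Casimir operator $\Omega_\tau=\frac12\mathsf h_\tau^2+\mathsf e_\tau\mathsf f_\tau+\mathsf f_\tau\mathsf e_\tau$.

Let $R$ be a complete local Noetherian $\cO$-algebra with residue field $\F$, written as a quotient of $\cO[[\Z_p^t]]$. For a finitely generated $R[[K]]$-module $M$ put
\[
M^{\mathrm{an}}=D(\Z_p^t\times K,E)\otimes_{\cO[[\Z_p^t\times K]]}M,
\]
where $D$ denotes the distribution algebra. This is an exact functor \cite{ST}.

\begin{definition}
The module $M$ \emph{has an infinitesimal character} if for every $\tau$ there is $P_\tau\in D(\Z_p^t,E)$ such that $\Omega_\tau-P_\tau$ kills $M^{\mathrm{an}}$.
\end{definition}

By exactness, this property passes to subquotients of $M^n$.

\begin{lemma}\label{lem:torus}
Suppose that $M$ has an infinitesimal character. Let $B$ be a flat $\varpi$-adically complete $\cO$-algebra, topologically of finite type, and let $R\to B$ be continuous. Let $N$ be the quotient of $B[[K]]\otimes_{R[[K]]}M$ by its $\varpi$-power torsion. Then $N$ is finitely generated over $B[[\Gamma]]$.
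\end{lemma}

\begin{proof}
Let $\theta_1,\dots,\theta_d$ be a $\Z_p$-basis of $\cO_p$. The elements
\[
g_i=\exp(p^5\theta_i\mathsf e),\qquad g_i'=\exp(p^6\theta_i\mathsf f),\qquad g_i''=\exp(p^5\theta_i\mathsf h)
\]
form an ordered basis of $K$. All brackets in the Lie lattice of $K$ lie in $p^5$ times that lattice. Hence there is a $p$-valuation $\omega$ on $K$ with values $2,2,1$ on these elements and with $\omega([g,g'])>\omega(g)+\omega(g')$. It filters $(B/\varpi)[[K]]$, and the graded ring is the commutative polynomial ring
\[
G=(B/\varpi)[X_i,Y_i,Z_i: 1\le i\le d]
\]
on the symbols of $g_i-1$, $g_i'-1$, $g_i''-1$.

For rational $0<s<1$, let $D_s$ be the completion of $B[[K]][1/p]$ for the filtration in which $p$ has degree $1$ and the degrees of the above elements are multiplied by $s$. Its graded ring is $G[\pi^{\pm1}]$, where $\pi$ is the symbol of $\varpi$ \cite[\S4]{ST}. By hypothesis $\Omega_\tau$ acts on $D_s\otimes N$ as an element $P_\tau\in B[1/p]$ that is independent of $s$.

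\emph{Step 1.} Give $N/\varpi$ a good filtration. Choose a filtered free presentation $\overline F_2\to\overline F_1\to\overline F_0\to N/\varpi\to0$ whose associated graded sequence is exact. As $N$ is torsion free, it lifts to a presentation $F_2\to F_1\to F_0\to N\to0$. Filter $D_s\otimes F_\bullet$ by multiplying the degrees of the basis vectors by $s$.

Only finitely many degrees are involved, whereas multiples of $\varpi$ in $B[[K]]$ have degree bounded below by a positive constant independent of $s$. So for small $s$ these multiples do not contribute to the symbols of the differentials, and $\gr(D_s\otimes F_\bullet)=(\gr\overline F_\bullet)[\pi^{\pm1}]$. This complex is exact in degree one. The filtrations are complete, so $D_s\otimes F_1\to D_s\otimes F_0$ is strict. Therefore
\[
\gr(D_s\otimes N)=\gr(N/\varpi)[\pi^{\pm1}]
\]
for all small $s$. The symbol of $\Omega_\tau-P_\tau$ kills this module.

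\emph{Step 2.} Write the idempotent of $\cO_p\otimes\cO$ attached to $\tau$ as $\sum_i\theta_i\otimes c_{\tau i}$. Since $p$ is unramified, $(c_{\tau i})\in\GL_d(\cO)$. We have
\[
p^5\mathsf e_\tau=\sum_ic_{\tau i}\log g_i,\qquad p^6\mathsf f_\tau=\sum_ic_{\tau i}\log g'_i,\qquad p^5\mathsf h_\tau=\sum_ic_{\tau i}\log g''_i.
\]
Put $X_\tau=\sum_i\overline c_{\tau i}X_i$, and define $Y_\tau,Z_\tau$ in the same way.

Take $s=u/p^j$, where $j$ is a large multiple of $[\F:\F_p]$ and $u$ is rational with
\[
\frac1{p-1}<u<\frac p{2(p-1)}.
\]
For each basis element $g$, the unique term of least degree in $\log g$ is then $(g-1)^{p^j}/p^j$. Consequently the two summands of
\[
p^{10}\Omega_\tau=\tfrac12p^{10}\mathsf h_\tau^2+p^{10}(\mathsf e_\tau\mathsf f_\tau+\mathsf f_\tau\mathsf e_\tau)
\]
have degrees $2u-2j$ and $4u-1-2j$. Up to units, their symbols are $Z_\tau^{2p^j}$ and $(X_\tau Y_\tau)^{p^j}$. For large $j$, the degree of $p^{10}P_\tau$ exceeds both degrees.

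As $p\ge5$, the interval for $u$ contains $1/2$. A choice $u>1/2$ shows that a power of $Z_\tau$ kills $\gr(N/\varpi)$. A choice $u<1/2$ shows that a power of $X_\tau Y_\tau$ kills the same module.

\emph{Step 3.} It follows that $\gr(N/\varpi)$ is finite over $(B/\varpi)[X_\tau+Y_\tau]_\tau$. The generator $\gamma_i=\exp(p^5\theta_i(\mathsf e+p\mathsf f))$ of $\Gamma$ lies in $g_ig_i'K^p$, so $\gamma_i-1$ has symbol $X_i+Y_i$. By completeness, $N/\varpi$ is finite over $(B/\varpi)[[\Gamma]]$, and then $N$ is finite over $B[[\Gamma]]$.
\end{proof}

The ring $\Lambda=\cO[[K]][1/p]$ is Auslander regular. The grade of a non-zero finitely generated $\Lambda$-module is $3d$ minus the Gelfand--Kirillov dimension of the reduction of a lattice in it; see \cite[\S8]{ST} and \cite[Appendix]{GN}. In particular, a $\Lambda$-module that is finite over $\cO[[\Gamma]][1/p]$ has grade at least $2d$. If it has grade exactly $2d$, then it has positive rank over $\cO[[\Gamma]][1/p]$.

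\begin{proposition}\label{prop:fibres}
Suppose that $M$ has an infinitesimal character. Let $x_0:R\to\cO$ have kernel $\fp$, and assume:
\begin{enumerate}
\item $R_\fp$ is regular, and $M\otimes_{R,x_0}E\ne0$;
\item $R_\fp$ has a system of parameters $y_1,\dots,y_r,z_1,\dots,z_{2d}\in R$ such that $(y)$ is $M$-regular and $M/(y)$ is finite free over $\cO[[K]]$.
\end{enumerate}
Then $M\otimes_{R,x}E\neq0$ for every $x:R\to\cO$ on the irreducible component through $x_0$.
\end{proposition}

\begin{proof}
Put $n=r+2d$ and $J=(y,z)R_\fp$, and let $C=M\otimes^{\mathbf L}_RR_\fp/J$. The point $x_0$ is isolated in $\Spec R[1/p]/(y,z)$. Hence $C$ is a direct summand of the Koszul complex of $(y,z)$ on $M[1/p]$, which is quasi-isomorphic to the Koszul complex of $(z)$ on $M/(y)[1/p]$. So $C$ is a perfect complex over $\Lambda$ of homological amplitude $[0,2d]$.

Each Koszul homology module $H$ of $M$ has an infinitesimal character. Apply Lemma \ref{lem:torus}, with $B=\cO$, to the modules $\fp^iH/\fp^{i+1}H$. We find that each $H_i(C)$ is finite over $\cO[[\Gamma]][1/p]$, so it has grade at least $2d$. Together with the amplitude, this gives
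\[
\RHom_\Lambda(C,\Lambda)=X[-2d],\qquad X=\Ext^{2d}_\Lambda(H_0(C),\Lambda).
\]
By the Auslander condition $X$ has grade at least $2d$. Dualizing again shows that $H_i(C)=0$ for $i>0$. By (1) we have $C\neq0$, so $X\ne0$. Thus $H_0(C)$ has grade $2d$, and its rank $\mu$ over $\cO[[\Gamma]][1/p]$ is positive.

The module $R_\fp/J^m$ has a filtration with $\binom{m+n-1}n$ graded pieces isomorphic to $R_\fp/J$. Since the higher Tor groups vanish,
\begin{equation}\label{eq:rank}
\operatorname{rank}_{\cO[[\Gamma]][1/p]}\bigl(M\otimes_RR_\fp/J^m\bigr)=\mu\binom{m+n-1}n.
\end{equation}

Choose an affinoid in the standard exhaustion of the rigid generic fibre of $R$, large enough that $x$ and $x_0$ lie on one of its irreducible components \cite[\S2.3]{Con}. Let $R\to B$ be its standard flat model, and let $N$ be as in Lemma \ref{lem:torus}. The rings $R[1/p]$ and $B[1/p]$ have the same completion at $x_0$ \cite[\S7]{dJ}. So the quotients of $N[1/p]$ and $M[1/p]$ by powers of the ideal of $x_0$ agree.

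Let $\fq$ be the kernel of $x_0:B[[\Gamma]]\to\cO[[\Gamma]]$. The maximal ideal of $B[[\Gamma]]_\fq$ is generated by $n$ elements. The module $N_\fq$ is finite over this ring by Lemma \ref{lem:torus}, and it has dimension $n$ by \eqref{eq:rank}. Hence $B[[\Gamma]]_\fq$ is regular and $N_\fq$ has full support.

Let $\fp_0\subset B$ be the minimal prime under $x_0$ and $x$. Then $\fp_0B[[\Gamma]]$ is a prime contained in $\fq$, so it lies in the support of $N$. That support is closed, so it also contains the kernel of $x:B[[\Gamma]]\to\cO[[\Gamma]]$. Thus $M\otimes_{R,x}E=N\otimes_{B,x}E\ne0$.
\end{proof}

\section{Galois deformation theory}\label{sec:def}

\subsubsection*{Local deformation rings}

Let $L/\Q_p$ be finite unramified. A \emph{weight} is a tuple $k=(k_\tau)_{\tau:L\to E}$ of integers $k_\tau\ge2$ of the same parity. Fix an integer $w$ of that parity and put $m_\tau=(w-k_\tau)/2$. Let $\sigma$ denote the arithmetic Frobenius, acting on the embeddings.

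\begin{definition}\label{def:ample}
The weight $k$ is \emph{ample} if $p(k_\tau-2)>k_{\sigma^{-1}\tau}-2$ for all $\tau$.
\end{definition}

Every parallel weight $k\ge3$ is ample. Weights and ample weights for $F$ are defined in the same way, using all embeddings $F\to E$.

Fix $\rb:G_L\to\GL_2(\F)$ and a lift of $\det\rb$ that is an unramified twist of $\varepsilon^{w-1}$. Let $R^k$ be Kisin's ring of crystalline lifts with this determinant and with $\tau$-Hodge--Tate weights $\{m_\tau,m_\tau+k_\tau-1\}$ \cite{Kis1}. It is reduced and flat over $\cO$. If it is non-zero, then $R^k[1/p]$ is regular and equidimensional of dimension $3+[L:\Q_p]$. The family of filtered $\varphi$-modules in \cite{Kis1} gives an element $a\in R^k[1/p]$ whose value at a lift $r$ is
\[
a(r)=p^{-\sum_\tau m_\tau}\tr\bigl(\varphi^{[L:\Q_p]}\mid D_{\mathrm{cris}}(r^\vee)\bigr),
\]
the trace being taken over $L\otimes E$. These values are integral by weak admissibility, so $a$ is integral over $R^k$ \cite[\S7.3]{dJ}. We define
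\[
\Rb{}^k=R^k[a]\subset R^k[1/p].
\]
It is a finite product of complete local rings. Twisting by unramified characters shows that, after enlarging $E$, it is unchanged if we alter the chosen determinant or replace $\rb$ by an unramified twist.

\subsubsection*{Global deformation rings}

Let $\rhob:G_F\to\GL_2(\F)$ be modular with non-solvable image. As $p\geq 5$ is unramified in $F$, it satisfies the Taylor--Wiles conditions. Fix a weight $k$ for $F$ and a lift $\chi=\psi\varepsilon^{w-1}$ of $\det\rhob$, where $\psi$ has finite order and is unramified at $p$. Let $\Sigma$ be a finite set of finite places prime to $p$ such that $\rhob$ and $\psi$ are unramified outside $S=\Sigma\cup\Sigma_p$.

Let $R_v^\square$ be the unrestricted local lifting ring with determinant $\chi$. For $v\in\Sigma$, let $R_v=\Rb_v$ be the reduced flat quotient of $R_v^\square$ given by a non-empty set of irreducible components. For $v\mid p$ put $R_v=R_v^k$ and $\Rb_v=\Rb{}_v^k$, and assume these are non-zero. Let $R_\loc$ and $\Rb_\loc$ be the completed tensor products over $v\in S$.

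Let $R$ be the ring of deformations of $\rhob$ that have determinant $\chi$, are unramified outside $S$, and satisfy the conditions $R_v$. A choice of framings gives a map $R_\loc\to R$, and we put $\Rb=\Rb_\loc\otimes_{R_\loc}R$. By \cite[\S4]{KW}, after setting the framing variables to zero, there is a presentation
\begin{equation}\label{eq:pres}
R=A/(f_1,\dots,f_n),\qquad A=R_\loc[[x_1,\dots,x_g]],\qquad n\le\dim A-1.
\end{equation}

\begin{lemma}\label{lem:finite}
The ring $R$ is finite over $\cO$. Every irreducible component of $\Spec R_\loc$ contains the image of a point of $\Spec R[1/p]$.
\end{lemma}

\begin{proof}
Let $v\mid p$. Every two-dimensional mod $p$ representation of $G_{F_v}$ has a potentially semistable lift with Hodge--Tate weights $\{0,1\}$ and tame inertial type. For a tr\`es ramifi\'ee representation take a twist of a semistable lift, and for the others see \cite[Appendix]{CEGS}.

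Consider the finitely many potentially semistable substacks of the Emerton--Gee stack attached to these types. Their special fibres are algebraic stacks of finite type, and together they contain every finite type point. So their union contains the reduced special fibre of the crystalline stack of weight $k$. The versal rings of all these stacks are Kisin's rings \cite[\S4.8]{EG}. Thus $\Spec R_v^k/\varpi$ is contained, as a set, in the union of the special fibres of finitely many lifting rings of weight two. Since $p$ is odd, we can fix the determinant of the latter to be the product $\chi_2$ of $\varepsilon$ and the Teichm\"uller lift of $\overline\varepsilon^{-1}\det\rhob$.

It follows that $\Spec R/\varpi$ is covered by the special fibres of finitely many global deformation rings of weight two. These are finite over $\cO$ \cite[\S6]{Sn1}. So $R/\varpi$ is Artinian, which proves the first claim.

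By \eqref{eq:pres}, the part of $\Spec R$ above any component of $\Spec R_\loc$ has dimension at least one. Being finite over $\cO$, it has a point of characteristic zero.
\end{proof}

\section{Modularity of the generic fibre}\label{sec:mod}

We use the following theorem of Jiang.

\begin{theorem}[\cite{J1} in parallel weight, \cite{J2} in general]\label{thm:jiang}
Suppose that a system of Hecke eigenvalues has a non-zero eigenspace in the completed cohomology, with $p$ inverted, of the Hilbert modular varieties of $F$. Suppose that its Galois representation is absolutely irreducible and is de Rham at all $v\mid p$, with Hodge--Tate weights $\{m_\tau,m_\tau+k_\tau-1\}$ for a weight $k$. Then it comes from a Hilbert eigenform of weight $k$.
\end{theorem}

\begin{proposition}\label{prop:modular}
Every point of $\Spec R[1/p]$ comes from a Hilbert newform of weight $k$.
\end{proposition}

\begin{proof}
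Let $\rho$ be the corresponding representation, which we may take over $\cO$. By Theorem \ref{thm:jiang} it suffices to show that $\rho$ has a non-zero eigenspace in completed cohomology. Let $\chi_2$ be as in the proof of Lemma \ref{lem:finite}. There is a residually trivial character $\eta$ with $\eta^2\chi=\chi_2$. Twisting by $\eta$ preserves completed cohomology at a small enough tame level, so we may consider $\rho'=\rho\otimes\eta$ instead. In the rest of this proof all lifting rings have determinant $\chi_2$.

For each $v\in\Sigma$ choose a component of $R_v^\square$ through $\rho'|_{G_{F_v}}$. There is a modular lift $\rho_0$ of $\rhob$, with determinant $\chi_2$ and unramified outside $S$, that lies on these components and is potentially Barsotti--Tate at $p$; see \cite[\S3.1]{Gee}, \cite{BLGG} and \cite[\S4.4]{GK}. For $v\mid p$ the ring $R_v^\square$ is a domain, whatever the coefficient field \cite{BIP}. Hence $\rho'$ and $\rho_0$ lie on a common irreducible component of $\widehat\bigotimes_{v\in S}R_v^\square$.

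Choose a tame level $U^p$ at which $\rho_0$ occurs, and let $Y(U)$ denote the Hilbert modular variety of level $U$. Let $H$ be the Pontryagin dual of the part of
\[
\varinjlim_{U_p}H^d(Y(U^pU_p),E/\cO)_{\rhob}
\]
on which the centre acts by the central character attached to $\chi_2$. Since $\rhob$ has non-solvable image, the localized cohomology vanishes outside degree $d$ at every level \cite{CT}. The patching construction of \cite[\S2]{CEGGPS} and \cite{GN} therefore gives a map
\[
S_\infty=\cO[[y_1,\dots,y_r]]\longrightarrow R_\infty=\Bigl(\widehat{\bigotimes}_{v\in S}R_v^\square\Bigr)[[x_1,\dots,x_g]],
\]
with $\dim R_\infty=\dim S_\infty+2d$, and an $R_\infty[[K]]$-module $M$. This module is finite free over $S_\infty[[K]]$, and $M/(y)=H$. The action on $H$ is through the unrestricted global deformation ring, which is a quotient of $R_\infty/(y)$. The module $M$ has an infinitesimal character, given by the Sen polynomials of the universal lifts \cite[\S\S8--9]{DPS}. (The identity holds on algebraic vectors by local-global compatibility, and these are dense because $M$ is free.)

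Let $x$ and $x_0$ be the points of $R_\infty$ given by $\rho'$ and $\rho_0$. We check the hypotheses of Proposition \ref{prop:fibres}. The fibre of $M$ at $x_0$ is non-zero. The local components of a cusp form are generic, so $H^2(F_v,\ad^0\rho_0[1/p])=0$ for all $v\in S$. Hence $R_\infty$ is regular at $x_0$.

Let $R'_\infty$ be the potentially Barsotti--Tate quotient of $R_\infty$ of the same type as $\rho_0$. It is regular at $x_0$ and has codimension $2d$, so near $x_0$ it is cut out by $2d$ elements $z_i\in R_\infty$. The corresponding patched module is finite free over $S_\infty$ and has $x_0$ in its support. So the component of $R_\infty'$ through $x_0$ is finite over $S_\infty$. Hence $(y,z)$ is a system of parameters at $x_0$.

Proposition \ref{prop:fibres} gives $H\otimes_xE=M\otimes_xE\ne0$. The continuous dual of this space is the required eigenspace.
\end{proof}

\section{Integral Hilbert cusp forms}\label{sec:coh}

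In this section $d\ge2$ and $k$ is ample. For the geometry we refer to \cite{Dia}. Let $X$ be a smooth projective toroidal compactification, over $W(\F)$, of a Hilbert--Blumenthal moduli scheme of neat level prime to $p$. We choose it so that the boundary $D$ has simple normal crossings. The Kodaira--Spencer isomorphism reads
\begin{equation}\label{eq:KS}
\Omega^1_X(\log D)\cong\bigoplus_\tau\omega_\tau^2.
\end{equation}
Cusp forms are sections of $\omega^k(-D)$, where $\omega^k=\bigotimes_\tau\omega_\tau^{k_\tau}$.

The next proof follows Deligne--Illusie \cite{DI}, Hara \cite{Har} and Lan--Suh \cite{LS}. That a splitting such as \eqref{eq:KS} removes the bound on the dimension is a known observation; compare \cite{AS}.

\begin{proposition}\label{prop:vanish}
We have $H^i(X_\F,\omega^k(-D))=0$ for $i>0$.
\end{proposition}

\begin{proof}
We work on $X_\F$. Write $\Omega^a=\Omega^a(\log D)$ and $\mathcal L=\omega^{k-2}$. By \eqref{eq:KS}, $\omega^k(-D)$ is the tensor product of $\mathcal L$ and the canonical bundle. By Serre duality we must show that $H^b(\mathcal L^{-1})=0$ for $b<d$.

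Let $\mathrm{Fr}$ be the Frobenius. As $(X,D)$ lifts to $W_2(\F)$, there is a morphism $\Omega^1[-1]\to\mathrm{Fr}_*\Omega^\bullet$ in the derived category that induces the inverse Cartier isomorphism \cite[\S4.2]{DI}. An ordering of the summands in \eqref{eq:KS} gives a section of $(\Omega^1)^{\otimes a}\to\Omega^a$ for every $a$. Compose it with the $a$-fold product of this morphism. The Cartier isomorphism is multiplicative, so we obtain
\begin{equation}\label{eq:DI}
\bigoplus_a\Omega^a[-a]\cong\mathrm{Fr}_*\Omega^\bullet.
\end{equation}

By \cite{Yang}, the class $\omega^\kappa$ is nef whenever $p\kappa_\tau\ge\kappa_{\sigma^{-1}\tau}$ for all $\tau$. As $k$ is ample, $\mathcal L$ is the sum of a nef class and a positive rational multiple of $\omega=\bigotimes_\tau\omega_\tau$. The bundle $\omega$ is the pullback of an ample class on the minimal compactification, and some effective divisor supported on $D$ is anti-ample relative to that compactification. So there is an effective $\Q$-divisor $D'$, supported on $D$ and with coefficients less than $1$, such that $\mathcal L(-D')$ is ample.

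Put $\mathcal L_j=\mathcal L^{p^j}(-\lfloor p^jD'\rfloor)$, so that $\mathcal L_0=\mathcal L$. We show by descending induction on $j$ that
\[
H^b(\Omega^a\otimes\mathcal L_j^{-1})=0\qquad\text{for }a+b<d.
\]
For large $j$ this follows from Serre duality and Serre vanishing. In general $\mathcal L_{j+1}^{-1}=(\mathrm{Fr}^*\mathcal L_j^{-1})(D_j)$ for a divisor with $0\le D_j\le(p-1)D$. For such a divisor the inclusion $\Omega^\bullet\to\Omega^\bullet(D_j)$ is a quasi-isomorphism \cite[\S3]{Har}. So \eqref{eq:DI} and the projection formula give
\[
\bigoplus_{a+b=n}H^b(\Omega^a\otimes\mathcal L_j^{-1})\cong\mathbb H^n(\Omega^\bullet\otimes\mathcal L_{j+1}^{-1}).
\]
For $n<d$ the right side vanishes, by the Hodge spectral sequence and the case $j+1$.
\end{proof}

Fix the central character attached to $\chi$, and assume that $\psi$ is unramified at all finite places. Let $U\subset\GL_2(\widehat\cO_F)$ be an open subgroup that is maximal at $p$ and contains the scalars $\widehat\cO_F^\times$. For $B=\cO$ or $\F$, let $S(U,B)$ be the module of geometric cusp forms of weight $k$ and level $U$ with this central character.

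To be precise, choose a prime $\fr$ of large residue characteristic, outside the level, with $N\fr\not\equiv\pm1\pmod p$. Such primes exist because $p\ge5$ is unramified in $F$. Forms of level $U$ are then the $\GL_2(\cO_F/\fr)$-invariant forms of the neat level $U\cap U(\fr)$.

\begin{corollary}\label{cor:bc}
We have $S(U,\cO)\otimes\F=S(U,\F)$. If $U'\subset U$ is a normal subgroup of the same kind, then
\[
\bigl(S(U',\cO)\otimes\F\bigr)^{U/U'}=S(U,\cO)\otimes\F.
\]
\end{corollary}

\begin{proof}
By Proposition \ref{prop:vanish}, cusp forms on the Hilbert--Blumenthal moduli schemes commute with reduction. One passes from these to $S(U,\cdot)$ in three steps.

The first is to take invariants under the group of totally positive units that are $1$ modulo $\fr$, modulo squares of units that are $1$ modulo $\fr$. The second is to take invariants under $\GL_2(\cO_F/\fr)$. Both groups have order prime to $p$, so these steps commute with reduction.

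The third is to take an eigenspace for the class group, acting through the centre. The space is a direct sum indexed by the narrow class group, and a central element permutes the summands through its square. So the Sylow $p$-subgroup of the class group permutes them freely, and this step also commutes with reduction.

For the second claim it remains to see that $S(U',\F)^{U/U'}=S(U,\F)$. This is \'etale descent on the open varieties of neat level, together with the Koecher principle. Cuspidality can be tested at level $U'$.
\end{proof}

\section{Cohen--Macaulayness of crystalline lifting rings}\label{sec:cm}

\begin{theorem}\label{thm:local}
Let $p\ge5$, let $L/\Q_p$ be finite unramified, and let $\rb:G_L\to\GL_2(\F)$ be continuous. For every ample weight $k$, the ring $\Rb{}^k$ is Cohen--Macaulay.
\end{theorem}

\begin{proof}
We may assume that $R^k\neq0$.

\emph{Step 1: globalization.} There are a totally real field $F$ and a modular representation $\rhob$ of $G_F$ with the following properties. The image of $\rhob$ is non-solvable, and $\rhob$ is unramified outside $p$. For all $v\mid p$ we have $F_v\cong L$, and $\rhob|_{G_{F_v}}$ is an unramified twist of $\rb$. See \cite[\S3]{Cal1}, \cite[Appendix A]{GK} and \cite[\S8]{Sn1}. After a real quadratic extension split at $p$, we may assume that $d$ is even.

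Use the weight $k$ at every $v\mid p$. Let $\psi$ be the Teichm\"uller lift of $\overline\varepsilon^{1-w}\det\rhob$, which is unramified at all finite places. We are in the setting of \S\ref{sec:def} with $\Sigma=\varnothing$, and each $\Rb_v$ is isomorphic to $\Rb{}^k$.

\emph{Step 2: Hecke algebras.} Let $Q$ be a set of Taylor--Wiles primes, with a chosen eigenvalue $\alpha_q$ of $\rhob(\mathrm{Frob}_q)$ for each $q\in Q$. Let $\Delta$ be the maximal $p$-quotient of $\prod_{q\in Q}(\cO_F/q)^\times$. Put $U_0=U_0(Q)$, and let $U_\Delta$ be the kernel of the map $U_0\to\Delta$ given by the ratio of the diagonal entries.

For $U=U_0$ or $U_\Delta$, let $\T(U)$ be the $\cO$-algebra of endomorphisms of $S(U,\cO)[1/p]$ generated by the $T_v$ for $v\nmid pQ$, the $U_q$ for $q\in Q$, the group $\Delta$, and the operators
\[
T_v^0=p^{-\sum_{\tau\mid v}m_\tau}T_v\qquad(v\mid p).
\]
Let $c(1,f)$ be the first Fourier coefficient of $f$. Up to units, the coefficients of the $q$-expansions of $f$ at the standard cusps are the numbers $c(1,tf)$, where $t$ runs through a set of operators that spans $\T(U)$ over $\cO$. The $q$-expansion principle therefore gives Hida's duality \cite[\S2]{Hid}:
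\begin{equation}\label{eq:dual}
S(U,\cO)=\Hom_\cO(\T(U),\cO).
\end{equation}

Let $\fm$ be the maximal ideal, in the algebra without the $T_v^0$, that is given by $\rhob$ and the $\alpha_q$. Put $\Tb_Q=\T(U_\Delta)_\fm$. Each automorphic representation contributes at most a line to the localized space of forms, so $\Tb_Q$ is reduced.

Let $R_Q$ be the deformation ring in which ramification at $Q$ is allowed. As usual there is a map $R_Q\to\Tb_Q$ whose image contains $\Delta$, the $U_q$, and the $T_v$ for $v\nmid pQ$. By local-global compatibility at $p$, after inverting $p$ it sends the element $a\in R_v[1/p]$ to $T_v^0$. Hence there is a surjection
\begin{equation}\label{eq:surj}
\Rb_\loc\otimes_{R_\loc}R_Q\longrightarrow\Tb_Q.
\end{equation}

\emph{Step 3: $\Tb_Q$ is free over $\cO[\Delta]$.} Let $n_0$ be the rank of $S(U_0,\cO)_\fm$. By \eqref{eq:dual} and Corollary \ref{cor:bc}, the space $\Tb_Q\otimes_{\cO[\Delta]}\F$ is dual to
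\[
\bigl(S(U_\Delta,\cO)_\fm\otimes\F\bigr)^\Delta=S(U_0,\cO)_\fm\otimes\F.
\]
So $\Tb_Q$ is generated by $n_0$ elements over $\cO[\Delta]$.

By the Jacquet--Langlands correspondence, ranks over $\cO$ can be computed on the definite quaternion algebra over $F$ that is split at all finite places. Its isotropy groups modulo the centre have order prime to $p$, because $[F(\zeta_p):F]>2$. So its forms of level $U_\Delta$ are free over $\cO[\Delta]$, with coinvariants the forms of level $U_0$ \cite[\S2]{Tay}. Hence $\Tb_Q$ has rank $|\Delta|n_0$ over $\cO$, and the surjection $\cO[\Delta]^{n_0}\to\Tb_Q$ is an isomorphism.

The $\Delta$-coinvariants of $\Tb_Q$ are thus torsion free, so they equal $\T(U_0)_\fm$. This ring is $\Tb_\varnothing$. Indeed the two involve the same newforms, and $U_q$ is a root of the Hecke polynomial that lies in $\Tb_\varnothing$ by Hensel's lemma.

\emph{Step 4: patching.} Add framings to \eqref{eq:surj} and patch over a sequence of sets $Q$, as in \cite[\S3]{Kis2}. This gives a power series ring $S_\infty=\cO[[y_1,\dots,y_r]]$ and a surjection
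\[
\Rb_\infty=\Rb_\loc[[x_1,\dots,x_g]]\longrightarrow\Tb_\infty,\qquad\dim\Rb_\infty=\dim S_\infty.
\]
By Step 3, $\Tb_\infty$ is a finite free $S_\infty$-algebra with $\Tb_\infty/(y)=\Tb_\varnothing$. So $\Tb_\infty$ is Cohen--Macaulay, and its spectrum is a union of irreducible components of $\Spec\Rb_\infty$.

The ring $\Rb_\infty$ is flat over $\cO$, and its generic fibre is the regular ring $R_\loc[[x_1,\dots,x_g]][1/p]$. So $\Rb_\infty$ is reduced, and its components correspond to those of $R_\loc$ and are disjoint in characteristic zero. By Lemma \ref{lem:finite}, each of them contains a point of $\Spec R[1/p]$. By Proposition \ref{prop:modular} this point comes from a newform of weight $k$, which has level one by local-global compatibility. The point therefore lies in $\Spec\Tb_\varnothing$.

Hence $\Spec\Tb_\infty$ contains every component, and $\Rb_\infty=\Tb_\infty$ is Cohen--Macaulay. As $\Rb_\infty$ is faithfully flat over $\Rb_v$, the ring $\Rb_v\cong\Rb{}^k$ is Cohen--Macaulay as well.
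\end{proof}

\section{Wiles defect of Hecke algebras in higher weight}\label{sec:defect}

We return to the general setting of \S\ref{sec:def}. Assume that $k$ is ample and that $R_v$ is Cohen--Macaulay for $v\in\Sigma$. For example, $R_v$ may be the minimal, Steinberg, unipotent or unrestricted ring of \cite[\S4]{BKM}.

Consider the newforms $f$ of weight $k$ whose Galois representations give points of $R$. Let $\Tb\subset\prod_f\cO$ be the $\cO$-algebra generated by the $T_v$ for $v\notin S$ and the $T^0_v$ for $v\mid p$. Fix one such $f$. Write $\lambda$ for the augmentations it defines, and put $V=\ad^0\rho_f[1/p]$ and $W=\ad^0\rho_f\otimes E/\cO$.

The generic fibre of each $\Rb_v$ is regular at $\lambda$. Since $R_v$ and $\Rb_v$ have the same generic fibre, the lattice $\Der(\Rb_v,\cO)$ of continuous $\cO$-linear derivations at $\lambda$ has finite index in $\Der(R_v,\cO)$. Define
\[
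c_v=\ell\bigl(\Phi_\lambda(\Rb_v)_{\mathrm{tors}}\bigr)+\ell\bigl(\Der(R_v,\cO)/\Der(\Rb_v,\cO)\bigr)-\delta_\lambda(\Rb_v).
\]
This depends only on $\rho_f|_{G_{F_v}}$ and the local condition. The middle term is zero for $v\nmid p$. For $v\mid p$ it measures the denominator of the derivative of $a$ along integral crystalline deformations.

\begin{theorem}\label{thm:global}
In this setting the following hold.
\begin{enumerate}
\item The natural map $\Rb\to\Tb$ is an isomorphism.
\item $\delta_\lambda(\Tb)=\sum_{v\in S}\delta_\lambda(\Rb_v)$.
\item $\ell(\Psi_\lambda(\Tb))=\ell(H^1_f(F,W))+\sum_{v\in S}c_v$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) With $A$ as in \eqref{eq:pres}, put $\Ab=\Rb_\loc\otimes_{R_\loc}A$, so that $\Rb=\Ab/(f_1,\dots,f_n)$. By Theorem \ref{thm:local}, $\Ab$ is Cohen--Macaulay. Its local factors all have dimension $\dim A$. By Lemma \ref{lem:finite}, $\Rb/\varpi$ is Artinian. Hence $n=\dim A-1$, and $f_1,\dots,f_n,\varpi$ is a regular sequence in $\Ab$. In particular $\Rb$ is finite flat over $\cO$.

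By Proposition \ref{prop:modular}, every point of $\Rb[1/p]=R[1/p]$ comes from a newform. The tangent space at such a point is its adjoint Bloch--Kato Selmer group, which vanishes by \cite{NT}. So $\Rb[1/p]=\prod_fE$, and $\Rb$ embeds in $\prod_f\cO$. The ring $R$ is generated by traces of Frobenius elements outside $S$, and the element $a$ at $v$ maps to $T_v^0$. So the image is $\Tb$.

(2) By \cite[\S\S3.4--3.5]{BKM}, the defect of a flat Cohen--Macaulay algebra is unchanged on passing to a quotient by a regular sequence in $\ker\lambda$, provided the quotient is finite flat with finite $\Phi_\lambda$. The defect is also additive in completed tensor products of reduced such algebras, and it vanishes for power series rings. Hence
\[
\delta_\lambda(\Tb)=\delta_\lambda(\Ab)=\sum_{v\in S}\delta_\lambda(\Rb_v).
\]

(3) The finite module $\Phi_\lambda(\Rb)$ is the quotient of $\Phi_\lambda(\Ab)$, which has rank $n$, by the classes of $f_1,\dots,f_n$. Let $\partial:\Der(A,\cO)\to\cO^n$ be evaluation on the $f_i$. Then
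\begin{align*}
\ell(\Phi_\lambda(\Rb))&=\ell\bigl(\Phi_\lambda(\Ab)_{\mathrm{tors}}\bigr)+\ell\bigl(\cO^n/\partial\Der(\Ab,\cO)\bigr)\\
&=\sum_{v\in S}\bigl(c_v+\delta_\lambda(\Rb_v)\bigr)+\ell(\operatorname{coker}\partial).
\end{align*}
The cokernel of $\partial$ is isomorphic to the kernel of $\partial\otimes E/\cO$. Now $\Der(A,\cO)\otimes E/\cO$ is the divisible part of $\Der(A,E/\cO)$. So this kernel consists of the derivations $R\to E/\cO$ whose restriction to each $R_v$ lifts to $\Der(R_v,E)$.

The space $\Der(R_v,E)$ consists of the cocycles whose class lies in $H^1_f(F_v,V)$. For $v\mid p$ this is \cite{Kis1}. For $v\nmid p$ it holds because $R_v^\square[1/p]$ is regular at $\lambda$ and $H^1_f(F_v,V)=H^1(F_v,V)$, both by genericity. Coboundaries with values in $W$ always lift to $V$. So the kernel is the group of classes in $H^1(F,W)$ that are unramified outside $S$ and lie in the image of $H^1_f(F_v,V)$ for every $v\in S$. This is $H^1_f(F,W)$. Subtracting (2) from the displayed formula gives (3).
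\end{proof}

\end{document}
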